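# Balanced Outcomes in Exchange Networks in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

A *balanced outcome* of an exchange network is a stable set of trades in which each trading pair follows Nash's bargaining solution. Kleinberg and Tardos [15] computed such outcomes in polynomial time, and Azar, Birnbaum, Celis, Devanur and Peres [2] showed that local renegotiation on a given optimal matching converges to one. How much work does it take to reach a balanced outcome? We show that, given the matching, it takes little more than reading the network. On $m$ edges of weight at most $W$, a deterministic algorithm finds the payoffs of a balanced outcome, the nucleolus, to within $\varepsilon$ in time $m^{1+o(1)}\log(W/\varepsilon)$. The same bound holds for the minimum balance problem and for infinity-harmonic functions on graphs, where the best bounds at high accuracy were of order $mn$ on $n$ vertices. We also show that approximating a balanced outcome is P-hard.

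# 1 Introduction

When people can trade only with their neighbors in a network, a person's position determines her bargaining power. Assignment markets in economics [29] and power-dependence theory in sociology [12] both try to predict who trades with whom, and on what terms. Such predictions are global: what one player can demand depends on the options of her neighbors, which depend on the options of theirs.

The standard model is a graph $G=(V,E)$ with positive integer weights $w_{uv}$. An *outcome* consists of a matching $M$ and an *allocation* $\mathbf x\ge 0$, with $x_u+x_v=w_{uv}$ for $uv\in M$ and $x_v=0$ for unmatched $v$. It is *stable* if $x_u+x_v\ge w_{uv}$ on every edge. The *alternative* of player $u$ is
$$\alpha_u=\max\Big\{0,\ \max_{v:\,uv\in E\setminus M}(w_{uv}-x_v)\Big\}.$$
A stable outcome is *balanced* [12, 25] if $x_u-\alpha_u=x_v-\alpha_v$ for every $uv\in M$.

Kleinberg and Tardos [15] proved that a balanced outcome exists whenever a stable one does, and computed one in polynomial time. Azar et al. [2] proved that repeatedly rebalancing single edges converges to one, with an exponential bound on the time. Both papers lead to the question of how quickly a balanced outcome can be reached at all. A stable allocation comes from one linear program. The known exact algorithms for balance solve a chain of up to $n$ optimization problems, each depending on the answer to the previous one. Is balance really that much more expensive than stability?

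*We show that it is not: given the matching, the payoffs of a balanced outcome can be computed to within $\varepsilon$, deterministically, in time $m^{1+o(1)}\log(W/\varepsilon)$.* The error is the distance to an exactly balanced allocation in every coordinate, and the output is exactly stable. The allocation we approximate is the nucleolus. It makes the sorted vector of slacks, from which the potential function of [2] is built, lexicographically largest.

We obtain this from an algorithm for the *minimum balance problem* [27, 31], which asks for node potentials in a digraph that lexicographically maximize the sorted reduced costs. The $O(mn+n^2\log n)$ bound of Young, Tarjan and Orlin [31] for that problem dates from 1991. Its special cases include max-balancing a matrix and computing an infinity-harmonic function on a graph, which is the value of tug-of-war [18, 24]. All of these can now be solved to high accuracy in almost-linear time.

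One might hope to use a few calls to a fast minimum-cost flow algorithm. There is an obstacle. Flow problems with polynomially bounded data lie in RNC [14], whereas we show that approximating a balanced outcome is P-hard. So the chain of dependent problems is unlikely to be shortened, and we amortize its cost instead.

In our algorithm every constraint demands more and more slack. An auxiliary circulation measures how contested each constraint is, and demands rise in increments inversely proportional to the flow. A constraint stops raising its demand when its flow becomes very large. A single potential function, of range $O(m\log m)$, pays for all raises and all changes of the circulation along the entire chain. A short argument about cycles then shows that errors do not compound from one link to the next.

Like [2], we first take the matching as given. On bipartite graphs it can be found within the same time bound. On general graphs it costs one unweighted matching computation, which is unavoidable (Appendix A).

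**Other Related Work**

The nucleolus [26] is usually computed by successive linear programs [20]. Solymosi and Raghavan [30] gave an $O(n^4)$ algorithm for assignment games. Biró, Kern and Paulusma [6] extended it, by doubling the graph, to all networks with a stable outcome; see the survey [5]. Our reduction uses a similar doubling. That the nucleolus is balanced is known [3, 25].

For minimum balance, Orlin and Végh [23] achieve balance up to a constant factor in time $O(m\sqrt n\log n)$. For a factor $1+\varepsilon$ their time grows roughly as $1/\varepsilon$. For infinity-harmonic functions, Lazarus et al. [18] gave a polynomial algorithm, and Kyng, Rao, Sachdeva and Spielman [17] achieved expected time $\widetilde O(mn)$. The algorithms of [17, 31] are exact. Ours is faster whenever at most $n^{1-\Omega(1)}$ bits per coordinate are needed.

Among local methods, Celis, Devanur and Peres [9] analyzed edge-balancing on a class of unweighted graphs. Bayati et al. [4] gave dynamics that satisfy their fixed-point equations up to $\varepsilon W$ after $O(1/\varepsilon^2)$ rounds. Local iterations for matrix balancing [28] and for infinity-harmonic functions [1] take $\widetilde\Theta(n^3)$ updates in the worst case.

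Our method builds on the $\ell_1$ interior point method of Chen et al. [11] and its incremental form [8]. We use the min-ratio cycle data structure of Chen, Kyng, Liu, Meierhans and Probst Gutenberg [10] as a black box. Two earlier ideas are especially close. In the algorithm of [10] for strongly connected components, a large flow on an edge certifies that it lies on a cycle. Liu [19] reads bounds on distances from the absence of an improving cycle, and uses the slope of a nonstandard barrier as an edge length. What is new here is the rule for raising and freezing demands, and the proof that one run solves the whole lexicographic problem.

**Future Directions**

Our algorithm is centralized, and the factor $m^{o(1)}$ inherited from [10] makes it impractical. A simple algorithm with polylogarithmic overhead would be valuable, as would a version that the players could carry out themselves. We also do not treat networks without a stable outcome, whose nucleolus is computable in polynomial time [16].

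# 2 The Rising-Demands Process

Let $G$ have $n$ vertices, $m$ edges, no isolated vertices, and weights at most $W$. Throughout, $0<\varepsilon\le 1/2$. Running times count arithmetic operations on numbers of $O(\log(W/\varepsilon))+\log^{O(1)}m$ bits.

The *slack* of a vertex $v$ is $x_v$, and that of an edge $uv$ is $x_u+x_v-w_{uv}$. For $S\subseteq V$, let $\nu(S)$ be the largest weight of a matching inside $S$, and call $x(S)-\nu(S)$ the *excess* of $S$. Among vectors $\mathbf x\ge0$ with $x(V)=\nu(V)$, the *nucleolus* is the one whose excesses, in non-decreasing order, are lexicographically largest. It is unique [26].

**Theorem 1.** *Suppose we are given a matching $M$ on which a stable outcome exists. The nucleolus $\mathbf x^*$ is a balanced allocation on $M$, and a deterministic algorithm finds a stable outcome $(M,\mathbf x)$ with $\|\mathbf x-\mathbf x^*\|_\infty\le\varepsilon$ in time $m^{1+o(1)}\log(W/\varepsilon)$.*

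We work with a more general problem. Let $D$ be a strongly connected digraph with a distinguished node $0$. It has no loops but may have parallel arcs. When we discuss $D$, the letters $n\ge2$ and $m\ge n$ count its nodes and arcs, and a *cycle* is a simple directed cycle. Each arc $a$ has a *cost* $c_a$ and an integer *rate* $\omega_a\in[1,U]$.

A *potential* $p$ assigns a real number to each node. For a vector $c$ on the arcs and $a=(i,j)$, write $c^p_a=c_a+p_i-p_j$. For a cycle $C$, write $c(C)=\sum_{a\in C}c_a$, so that $c^p(C)=c(C)$. The *level* of arc $a$ is
$$\sigma_a(p)=c^p_a/\omega_a .$$
Let $p^*$ be the potential with $p^*_0=0$ whose levels, in non-decreasing order, are lexicographically largest. Lemma 5 shows that it exists and is unique.

**Theorem 2.** *Suppose the costs are integers in $[-W,W]$ and $U\le m^{O(1)}$. A deterministic algorithm finds $p$ with $\|p-p^*\|_\infty\le\varepsilon$ in time $m^{1+o(1)}\log(W/\varepsilon)$. If each coordinate of $p^*$ has denominator at most $Q$, then $p^*$ itself can be found in time $m^{1+o(1)}\log(2WQ)$, without knowing $Q$.*

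Given values on some vertices of an undirected graph with edge lengths, the *lex-minimal extension* [17] minimizes the largest slope $|x_u-x_v|/\mathrm{length}(uv)$, then the second largest, and so on. This is the infinity-harmonic extension of the given values.

**Corollary 3.** *Each of the following can be computed to within $\varepsilon$ in every coordinate, deterministically, in time $m^{1+o(1)}\log(W/\varepsilon)$:*

1. *the lex-minimal extension of integer values in $[-W,W]$, on a connected graph with $m$ edges of polynomially bounded positive integer lengths;*
2. *the logarithms of the scaling factors that max-balance an irreducible matrix with $m$ nonzero entries, given the logarithms of their absolute values, all in $[-W,W]$.*

**Theorem 4.** *Approximating a player's payoff to within $1/4$ is P-hard, even on bipartite networks with polynomially bounded weights and a unique balanced outcome. There are also such networks with $O(n)$ edges whose balanced allocation takes $\Omega(n^2)$ bits to write as a list of fractions.*

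Thus an almost-linear bound has to depend on the accuracy. Theorem 4 and Corollary 3 are proved in Appendices B and C.

We now describe the process behind Theorem 2, for positive costs. Every arc has a *demand* $\theta_a$ and a *residual cost* $r_a=c_a-\omega_a\theta_a$. A potential with $\sigma_a(p)\ge\theta_a$ for all $a$ exists exactly when no cycle has negative residual cost. We also keep a positive circulation $f$ and positive *lengths* $\ell_a$, which one should think of as $1/f_a$. The state is *calm* if
$$r(C)\ge \ell(C)/2\qquad\text{for every cycle }C. \tag{1}$$

---

**Rising-Demands Process** (with threshold $0<\zeta\le\min_a c_a$)

Set every demand to $0$ and declare every arc active.

While some arc is active:

1. Change $f$, and with it $\ell$, until the state is calm.
2. Choose an active arc $a$ that minimizes $\theta_a+\ell_a/(4\omega_a)$.
3. If $\ell_a<\zeta$, *freeze* $a$, so that it is no longer active. Otherwise *raise* $\theta_a$ by $\ell_a/(4\omega_a)$, which lowers $r_a$ by $\ell_a/4$.

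Return a potential $p$ with $r^p\ge0$.

---

After a raise of $a$, inequality (1) leaves every cycle through $a$ with residual cost at least $\ell_a/4\ge\zeta/4$. Other cycles are unaffected. Hence at all times
$$r(C)\ge\zeta/4\qquad\text{for every cycle }C, \tag{2}$$
and the returned potential exists. Section 3 shows what the process computes, and Section 4 shows how to run it quickly.

# 3 Characterization of the Output

For a nonempty proper set $S$ of nodes, let $\mathrm{out}(S)$ be the smallest level of an arc leaving $S$, and $\mathrm{in}(S)$ the smallest level of an arc entering $S$. Call $p$ *$\delta$-cut-balanced* if $|\mathrm{out}(S)-\mathrm{in}(S)|\le\delta$ for all such $S$, and *cut-balanced* if this holds with $\delta=0$. Write $\mathrm{osc}(d)=\max_i d_i-\min_i d_i$.

For $\delta=0$ the next lemma is classical [27], and a multiplicative version of part 3 appears in [23]. It holds for arbitrary real costs.

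**Lemma 5.**

1. *A lexicographically optimal potential exists, and every such potential is cut-balanced.*
2. *If $p$ is $\delta$-cut-balanced and $p'$ is cut-balanced, then $\mathrm{osc}(p-p')\le nU\delta/2$. In particular, $p^*$ is the only cut-balanced potential with $p_0=0$.*
3. *If every arc $e$ lies on a cycle whose levels are all at most $\sigma_e(p)+\delta$, then $p$ is $\delta$-cut-balanced. For $\delta=0$ the converse holds.*

*Proof.* For part 1, fix $p_0=0$. By strong connectivity, the potentials whose smallest level is at least that of the zero potential form a compact set. The entries of the sorted level vector are continuous, so they can be maximized in turn.

If a maximizer is not cut-balanced, some $S$ has $\mathrm{out}(S)<\mathrm{in}(S)$, after complementing if necessary. Add a small positive constant to $p$ on $S$. The arcs leaving $S$ rise, those entering $S$ stay above the old value of $\mathrm{out}(S)$, and no other level changes. This is a lexicographic improvement, a contradiction.

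For part 2, sort the coordinates of $p-p'$. Consider a gap of size $t$ between consecutive values, and let $S$ be the nodes above it. In passing from $p'$ to $p$, the value $\mathrm{out}(S)$ rises by at least $t/U$ and $\mathrm{in}(S)$ falls by at least $t/U$. So $t\le U\delta/2$, and there are fewer than $n$ gaps.

For part 3, take an arc $e$ attaining $\mathrm{out}(S)$. Its cycle re-enters $S$, so $\mathrm{in}(S)\le\mathrm{out}(S)+\delta$. The complement of $S$ gives the other inequality. For the converse, let $e=(i,j)$, and let $S$ be the nodes reachable from $j$ along arcs of level at most $\sigma_e$. If $i\notin S$, then $\mathrm{in}(S)\le\sigma_e<\mathrm{out}(S)$, so $p$ is not cut-balanced. □

We need two further statements. The first concerns the process, and the second connects it to bargaining.

**Proposition 6.** *Suppose that the process terminates, and that every arc, at the moment it is frozen, lies on a cycle $C$ with $r(C)\le B$. Then the output is $2B$-cut-balanced.*

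**Proposition 7.** *Suppose that a stable outcome exists on $M$. In linear time one can build a digraph with $O(m)$ arcs and unit rates, whose nodes are $0$ and the matched players, with the following property. Give each matched player $v$, with partner $v'$, the payoff $w_{vv'}/2+p^*_v$, and give the other players $0$. This allocation is balanced and equals the nucleolus.*

## The Output is Nearly Cut-Balanced

*Proof of Proposition 6.* Fix an arc $e$. Let $\theta$ and $r$ denote the demands and residual costs at the moment $e$ is frozen. Let $C$ be its cycle, and put $\tau=\max_b\theta_b$. We first show that
$$\tau\le\theta_e+B. \tag{3}$$

This is clear if $\tau=0$. Otherwise, consider the earlier calm state in which an arc was chosen and then raised to $\tau$. Define $\theta'_b=\tau$ for the arcs that were active then, which include $e$, and $\theta'_b=\theta_b$ for the others.

By the rule for choosing arcs, moving the demand of an active arc $b$ to $\tau$ in that state would have lowered its residual cost by at most a quarter of its length. By (1), the costs $c_b-\omega_b\theta'_b$ therefore have no negative cycle. Since $\theta\le\theta'$,
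$$B\ \ge\ r(C)\ \ge\ \sum_{b\in C}\omega_b(\theta'_b-\theta_b)\ \ge\ \tau-\theta_e .$$
This proves (3).

Let $p$ be the output. Residual costs only decrease, so $r^p_a\ge0$ for every arc $a$. These numbers sum to at most $B$ around $C$. Hence every $a\in C$ satisfies
$$\sigma_a(p)=\theta_a+r^p_a/\omega_a\le\tau+B\le\theta_e+2B\le\sigma_e(p)+2B .$$
Now apply Lemma 5(3). □

## Cut-Balanced Potentials Give Balanced Outcomes

*Proof of Proposition 7.* For matched $v$, put $h_v=w_{vv'}/2$ and $[v]=v$. For unmatched $v$, put $h_v=0$ and $[v]=0$. Set $0'=0$. The digraph has the following arcs:

- for each matched $v$, the arcs $(v,0)$ and $(0,v')$, of cost $h_v$;
- for each $uv\in E\setminus M$, the arcs $([u],[v]')$ and $([v],[u]')$, of cost $h_u+h_v-w_{uv}$.

It is strongly connected through $0$. It has no loops, because stability forbids an edge between two unmatched players.

Call $p$ *odd* if $p_{i'}=-p_i$ for all $i$. For odd $p$, put $x_v=h_v+p_{[v]}$. The level of each arc is then the slack of the vertex or edge that created it. Thus stable allocations on $M$ correspond exactly to odd potentials with no negative level.

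The map $(i,j)\mapsto(j',i')$ exchanges the two arcs of each pair. So the *reflection* $\tilde p_i=-p_{i'}$ of any potential $p$ has the same multiset of levels as $p$. By uniqueness, $p^*$ is odd. Some potential has no negative level, so $p^*$ has none, and it defines a stable allocation $\mathbf x^*$.

For a matched player $v$, the definitions give $\mathrm{out}(\{v\})=x^*_v-\alpha_v$ and $\mathrm{in}(\{v\})=x^*_{v'}-\alpha_{v'}$. These are equal, so $\mathbf x^*$ is balanced.

It remains to identify the nucleolus. Fix an optimal matching inside each $S\subseteq V$. The excess of $S$ is the sum of the slacks of the edges of this matching and of the vertices of $S$ that it misses. So $\mathbf x^*$ has no negative excess, and therefore neither does the nucleolus $\mathbf z$. Also $z(V)=\nu(V)=w(M)$, so $\mathbf z$ is a stable allocation on $M$.

Suppose that $\mathbf z\ne\mathbf x^*$. Among the arcs whose levels differ under the two allocations, let $e$ have the smallest level $t$ under $\mathbf x^*$. By Lemma 5(3), $e$ lies on a cycle whose levels under $\mathbf x^*$ are at most $t$. The changes sum to zero around this cycle, so one of its arcs has a strictly smaller level under $\mathbf z$. Thus some vertex or edge has a changed excess that is below $t$ under $\mathbf z$.

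On the other hand, any excess that changes contains a changed slack. Edges of $M$ and unmatched players have slack zero under both allocations, so this slack is the level of an arc. The excess is therefore at least $t$ under $\mathbf x^*$. Unchanged excesses do not affect a lexicographic comparison, so $\mathbf x^*$ is better than $\mathbf z$, a contradiction. □

# 4 Convergence

The main step is the following bound for small costs.

**Proposition 8.** *If the costs and rates are positive integers bounded by $m^{O(1)}$, then a $1$-cut-balanced potential, with coordinates of $O(\log m)$ bits, can be found deterministically in time $m^{1+o(1)}$.*

We use two known results. The first is the min-ratio cycle solver of [10, Definition 3.7 and Theorem 3.8], which is restated in [19, Section 2.2]. Circulations in it may have entries of either sign. Lengths, their inverses, gradients and flows are polynomially bounded.

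**Fact 9.** *There is a number $\kappa=\mu^{-o(1)}\le1$ such that, for any $s\in(0,1)$, the following deterministic data structure exists. It holds a graph with at most $\mu$ edges, lengths $\ell_e>0$, gradients $g_e$, and a circulation $f$. It supports three operations.*

- *Insert adds an edge, with a given length and gradient, and with zero flow.*
- *Step does one of two things. It may certify that every circulation $\Delta$ satisfies $g\cdot\Delta\ge-\frac14\sum_e\ell_e|\Delta_e|$. Otherwise it adds to $f$ a circulation $\Delta$ with*
$$\sum_e\ell_e|\Delta_e|\le s,\qquad g\cdot\Delta\le-\kappa s,$$
*and reports some edges together with their flows. Every unreported edge then satisfies $\ell_e|f_e-\bar f_e|\le s^2$, where $\bar f_e$ is its last reported, or initial, flow.*
- *Update changes the length and gradient of an edge reported by the latest Step.*

*The first $t$ calls to Step report at most $t/s$ edges in total. The amortized time is $\mu^{o(1)}$ per initial edge, operation and reported edge.*

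To obtain this form, let $\gamma=\mu^{o(1)}$ be the approximation factor of the solver. Take its quality parameter to be $q=1/(4\gamma)$, its step size to be $qs$, and its accuracy to be $s^2$. Then put $\kappa=q^2$.

**Fact 10** ([7]). *A minimum-cost flow with polynomially bounded integer capacities and demands, and integer costs in $[-W,W]$, can be found deterministically in time $m^{1+o(1)}\log(2W)$.*

In particular, if integer costs $r$ have no negative cycle, we can find $p$ with $r^p\ge0$ in this time. Send one unit from node $0$ to every other node, with capacity $n$ on each arc. An optimal flow uses only arcs of shortest paths, so the distances from $0$ can be read from its support.

## Running the Process

We may assume that $m$ is large, by duplicating arcs. Multiply the costs by the largest power of two $\delta$ that makes them all at most $1/(3m)$. We now need a $\delta$-cut-balanced potential. Let $\zeta\le\delta$ be the largest power of two such that
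$$16mL\zeta\le\delta,\qquad\text{where } L=\ln(8m/\zeta).$$
Then $\zeta\ge m^{-O(1)}$ and $3\le L=O(\log m)$. Apply Fact 9 with $\mu=m^2$ and $s=\kappa/100$. Let $\lambda$ be the largest power of two not exceeding $s\zeta/(16m^2L)$.

The potential function is
$$\Phi=\sum_a\Big(r_af_a+\frac1{f_a}-\ln f_a\Big).$$
Its derivative in $f_a$ is $r_a-\psi(f_a)$, where $\psi(y)=1/y+1/y^2$.

For the initial circulation, fix spanning trees directed away from and toward node $0$. For each arc, send one unit from $0$ to its tail, across the arc, and back to $0$. Subtree sums give this flow in linear time. It satisfies $1\le f_a\le2m+1$, so initially $\Phi\le2m$.

In the data structure, each arc $a$ is subdivided into two consecutive edges.

- The *main edge* carries the flow $f_a$. Its length $\ell_a$ is $\psi(\bar f_a)$, rounded up to a multiple of $\lambda$, and its gradient is $-\ell_a$. Both are updated whenever this edge is reported.
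- The *cost edge* has length $\lambda$ and gradient $r_a$.

All inserted edges will be parallel to cost edges, so the flows on the main edges always form a circulation in $D$. To carry out line 1 of the process, we call Step until it returns a certificate.

A raise needs more care, because Fact 9 lets us update only reported edges. We force a report as follows.

1. Record $d=\ell_a/4$. Insert a *probe* parallel to the cost edge of $a$, with length $\lambda$ and gradient $r_a-\lambda$.
2. Call Step until a single call reports both the probe and this cost edge. That call is the *closing step*.
3. Lower $r_a$ by $d$ and update the cost edge. *Retire* the probe by giving it length $1/s$ and gradient $0$.

While the probe is in place, going forward along it and backward along the cost edge has gradient $-\lambda$ and length $2\lambda$. So Step cannot return a certificate during a raise. Every step that moves flow and is not a closing step is called *ordinary*.

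## One Potential Pays for Every Step

**Lemma 11.** *If $f>0$, inequality (2) holds, and $\Phi\le3m$, then*
$$\Phi\ge-mL,\qquad r\cdot f\le4mL,\qquad \frac1{2mL}\le f_a\le\frac{16m^2L}{\zeta}\quad\text{for all }a .$$

*Proof.* Decompose $f$ into cycles. Each has at most $m$ arcs, so (2) gives $r\cdot f\ge\zeta\|f\|_1/(4m)$. Since $\ln y\le\zeta y/(8m)+L$, we get $\sum_a\ln f_a\le\frac12r\cdot f+mL$. Hence
$$3m\ \ge\ \Phi\ \ge\ \tfrac12\,r\cdot f+\sum_a\frac1{f_a}-mL .$$
All the claims follow, using $L\ge3$. □

In the next two lemmas we assume inductively that the hypotheses of Lemma 11 have held so far. Then $\lambda\le s/\bar f_a$, which gives
$$1/\bar f_a\le\psi(\bar f_a)\le\ell_a\le(1+s)\psi(\bar f_a),\qquad\lambda\le s\ell_a. \tag{4}$$
Also $|r_a|\le1$, since every residual cost is at most $1/(3m)$ and every arc lies on a cycle of positive residual cost.

A certificate, applied to the main and cost edges along a cycle $C$, says that
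$$r(C)-\ell(C)\ge-\tfrac14\big(\ell(C)+\lambda|C|\big)\ge-\tfrac12\ell(C).$$
So line 1 does end in a calm state.

**Lemma 12.** *A step changes each $f_a$ by at most $2sf_a$. An ordinary step lowers $\Phi$ by at least $\kappa s/2$. A closing step increases $\Phi$ by at most $s$.*

*Proof.* Let $\Delta_a$ be the change on the main edge of $a$. By Fact 9 and (4), we have $|f_a-\bar f_a|\le s^2\bar f_a$ before the step, and $|\Delta_a|\le s\bar f_a\le2sf_a$.

Every $y$ between the old and new flows is thus within $2s\bar f_a$ of $\bar f_a$. As $s\le1/100$, this gives $1-4s\le\psi(y)/\psi(\bar f_a)\le1+5s$, and so $|\psi(y)-\ell_a|\le5s\ell_a$. Integrating, $\Phi$ increases by at most
$$\sum_a(r_a-\ell_a)\Delta_a+5s^2 .$$

Let $\Delta_{\rm pr}$ be the change on the current probe, or $0$ if there is none. By conservation of flow, $\Delta_a$ is the sum of the changes on the cost edge of $a$ and on the probes parallel to it. Therefore
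$$\sum_a(r_a-\ell_a)\Delta_a=g\cdot\Delta+\lambda\Delta_{\rm pr}+\sum_{e\text{ retired}}r_{a(e)}\Delta_e ,$$
where $a(e)$ is the arc to which $e$ belongs. Retired probes have length $1/s$, so the last sum is at most $s^2$. Thus $\Phi$ increases by at most
$$-\kappa s+\lambda|\Delta_{\rm pr}|+6s^2. \tag{5}$$
We always have $\lambda|\Delta_{\rm pr}|\le s$, which proves the claim for closing steps.

In an ordinary step during a raise, the probe or its cost edge goes unreported. The change on that edge is at most $2s^2/\lambda$ in absolute value. The other edges at the subdividing node have length at least $\lambda/s$, so their absolute changes total at most $s^2/\lambda$. By conservation, $\lambda|\Delta_{\rm pr}|\le3s^2$. For every ordinary step, (5) is therefore at most $-\kappa s+9s^2\le-\kappa s/2$. □

**Lemma 13.** *In each raise, the ordinary steps and the change of $r_a$ together lower $\Phi$ by at least $\kappa/20=5s$.*

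*Proof.* The raise ends, because ordinary steps lower $\Phi$ by a fixed amount and $\Phi\ge-mL$. Suppose it takes $t$ steps.

If $t>1/(8s)$, then at least $1/(10s)$ of them are ordinary, and Lemma 12 gives the claim.

Otherwise, $f_a$ keeps at least a fraction $(1-2s)^t\ge3/4$ of its value during the raise. At the start, $df_a=\ell_af_a/4\ge(1-s^2)/4$. So lowering $r_a$ by $d$ lowers $\Phi$ by at least $\frac3{16}(1-s^2)\ge\kappa/20$. □

*Proof of Proposition 8.* By Lemma 12, the flow stays positive and only closing steps can increase $\Phi$. By Lemma 13, each such increase is at most a fifth of the decrease in the same raise. Hence $\Phi\le2m+s\le3m$ throughout. Inequality (2) is maintained because raises are chosen in calm states. This completes the induction.

Since $\Phi\ge-mL$, all decreases of $\Phi$ add up to $O(mL)$. There are therefore $O(mL/\kappa)$ raises and $O(mL/\kappa^2)$ ordinary steps. There is one closing step per raise, and one certificate per raise or freeze. So the process terminates after $m^{1+o(1)}$ operations and reports, and the graph never has more than $m^2$ edges.

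Lemma 11 bounds the flows and lengths of the main edges. Other flows change by at most $s/\lambda$ per step. All quantities are thus polynomially bounded, as Fact 9 requires. The active arcs are kept in a priority queue, whose keys change only at reports and raises. The final residual costs are multiples of $\lambda/4$, so Fact 10 produces the output. The total time is $m^{1+o(1)}$.

Finally, consider the moment an arc $e$ is frozen. Then $\ell_e<\zeta$, so $\bar f_e>1/\zeta$ and $f_e\ge1/(2\zeta)$. In a cycle decomposition of $f$, the cycles through $e$ carry total flow $f_e$, and all cycles have positive residual cost. So some cycle through $e$ has
$$r(C)\le\frac{r\cdot f}{f_e}\le8mL\zeta\le\delta/2 .$$
By Proposition 6, the output is $\delta$-cut-balanced. □

## Each Run Halves the Error

*Proof of Theorem 2.* We maintain a potential $p$ and a power of two $\eta$ with $\mathrm{osc}(p-p^*)\le\eta$. The zero potential is $2W$-cut-balanced. By Lemma 5(2), we may start with $p=0$ and $\eta\le2nUW$. It suffices to halve $\eta$ in time $m^{1+o(1)}$.

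We first shrink the large gaps between levels. Put $k_a=\lfloor\sigma_a(p)/\eta\rfloor$. Sort the distinct values of $k_a$, move the smallest to $1$, and replace every gap larger than $4$ by a gap of $4$. Let $k'_a$ be the resulting values, and define
$$c'_a=c^p_a-\omega_a(k_a-k'_a)\eta .$$
Then $\eta\le c'_a/\omega_a\le4m\eta$.

We claim that $p^*-p$ is cut-balanced for the costs $c'$. Its level on arc $a$ is $\sigma_a(p^*)-(k_a-k'_a)\eta$. Two arcs with the same shift $k_a-k'_a$ therefore compare exactly as they do under $c$ and $p^*$.

If $a$ and $b$ have different shifts, say with $k_a<k_b$, then both $k_b-k_a$ and $k'_b-k'_a$ are at least $4$. So the level of $b$ under $p$ exceeds that of $a$ by more than $3\eta$, with or without the shifts. Passing from $p$ to $p^*$ moves each level by at most $\eta$, so $b$ stays above $a$ in both instances. Being cut-balanced depends only on the order of the levels, and the claim follows.

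Let $u$ be the largest power of two not exceeding $\eta/(2nU)$. The costs $\lceil c'_a/u\rceil$ are positive integers of size $O(mnU^2)$. Proposition 8 finds a $1$-cut-balanced potential $z$ for them. Rounding raised each level by between $0$ and $1$, so $uz$ is $2u$-cut-balanced for $c'$. By Lemma 5(2),
$$\mathrm{osc}(p+uz-p^*)\le nUu\le\eta/2 .$$
Replace $p$ by $p+uz$ and repeat. After $O(\log(mW/\varepsilon))$ runs we have $\eta\le\varepsilon$, and we subtract $p_0$ from every coordinate.

For the exact statement, start with $b=\lceil\log_2(2mW)\rceil$ and double $b$ repeatedly. Each time, compute $p^*$ to within $2^{-2b-2}$. By continued fractions, replace each coordinate by the nearest fraction with denominator at most $2^b$. Once $2^b\ge Q$, the result is $p^*$.

We recognize $p^*$ using Lemma 5(3). Add the arcs in groups of equal level, in increasing order. After each group, check that all its arcs lie within strongly connected components, and contract these components. This test takes $O(m\log m)$ operations. □

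*Proof of Theorem 1.* Apply Theorem 2 to the digraph of Proposition 7, whose costs become integers when doubled. This gives $p$ with $\|p-p^*\|_\infty\le\varepsilon$. To restore exact stability, put
$$\hat p_j=\min_i\big(p_i+\mathrm{dist}_c(i,j)\big).$$
It can be computed by Dijkstra's algorithm, after Fact 10 has supplied nonnegative reduced costs.

This is the largest potential below $p$ with no negative level. The potential $p^*-\varepsilon$ is one such potential, so $p^*-\varepsilon\le\hat p\le p^*+\varepsilon$. The average of $\hat p$ and its reflection is odd, has no negative level, and is within $\varepsilon$ of $p^*$. It defines the required stable allocation. □

# A Finding the Matching

By linear programming duality, a stable outcome exists on $M$ exactly when $M$ is a maximum fractional matching [2, 15]. The following standard reduction finds such a matching or shows that there is none.

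First compute $\mathbf y\ge0$ of minimum sum subject to $y_u+y_v\ge w_{uv}$ on every edge. To do so, solve the same problem on the bipartite double cover of $G$, by one minimum-cost flow and one shortest-path computation. Then average the values of the two copies of each vertex. By complementary slackness, we need a matching of tight edges that covers every $v$ with $y_v>0$.

Take two copies of the graph of tight edges, and join the two copies of each $v$ with $y_v=0$. This graph has a perfect matching exactly when the required matching exists, and the restriction to one copy is then such a matching.

If $G$ is bipartite, so is this graph, and Fact 10 finishes the job within the time of Theorem 1. In general the additional cost is $O(m\sqrt n)$ by [21]. A recent preprint [22] gives a randomized $m^{1+o(1)}$ algorithm for this step. With it, the whole computation takes almost-linear time on every graph.

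The matching computation cannot be avoided. If a graph with unit weights has a perfect matching, then it has a balanced outcome, and the matching of every balanced outcome is perfect.

# B Proof of Theorem 4

We reduce from the monotone circuit value problem, which is P-complete [13]. Number the gates $1,\dots,N$ in topological order, with gate $N$ the output. Put $k=2N$ and $H=3N+3$. We build a digraph together with a potential $p$ that has $p_0=0$. Each gate $g$ has a node $g$ and a gadget.

- *An input of value $\beta\in\{0,1\}$.* Add the arc $(0,g)$ of cost $3g+\beta$ and the arc $(g,0)$ of cost $3g-\beta$. Put $p_g=\beta$.
- *An OR gate.* Add a path of $k$ arcs from $0$ to $g$ through new nodes, and an arc from $g$ to each of its inputs. All these arcs cost $3g$. Let $y$ be the largest potential of an input. The node of the path at distance $j$ from $0$ gets potential $jy/(k+1)$.
- *An AND gate.* Do the same with all arcs reversed, and with $y$ the smallest potential of an input.

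Finally, add *default* arcs $(i,0)$ and $(0,i)$ of cost $H$ for every node $i\ne0$. All rates are $1$. The digraph does not depend on $p$ and can be built in logarithmic space.

All potentials lie in $[0,1]$. So the levels in gadget $g$ lie in $[3g-1,3g+1]$, below those of later gadgets and of default arcs. In an OR gadget, the path arcs and the arc to a largest input have level $3g-y/(k+1)$, and no arc of the gadget is lower. The corresponding level is $3g+y/(k+1)$ in an AND gadget, and $3g$ in an input gadget. Hence
$$\mathrm{out}(\{i\})=\mathrm{in}(\{i\})\qquad\text{for all }i\ne0. \tag{6}$$
Moreover, from every node one can reach $0$ by following lowest outgoing arcs. One can also reach $0$ by following lowest incoming arcs backward.

We claim that $p$ is the only solution of (6) with $p_0=0$. Let $p+d$ be a solution with $d_0=0$, and suppose that $i\ne0$ minimizes $d$. No arc entering $i$ has fallen in level. By (6), a lowest outgoing arc $(i,j)$ under $p$ has not fallen either, so $j$ also minimizes $d$. Following such arcs to node $0$ gives $\min d=0$. The symmetric argument gives $\max d=0$.

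We now turn the digraph into a bipartite network. Each node $i\ne0$ becomes a buyer $b_i$ and a seller $s_i$, joined by an edge of weight $2H$. These edges form $M$. A non-default arc $(i,j)$ of cost $c$ becomes:

- the edge $b_is_j$ of weight $2H-c$, if $i,j\ne0$;
- an edge of weight $H-c$ from $b_i$ to a new leaf, if $j=0$;
- an edge of weight $H-c$ from $s_j$ to a new leaf, if $i=0$.

Write allocations on $M$ as $x_{b_i}=H+p_i$ and $x_{s_i}=H-p_i$. The slacks of the edges outside $M$ are the levels of the corresponding arcs, and the slacks of the matched players are the levels of the default arcs. So the balance equations are exactly (6).

For our potential $p$ all these slacks are positive. The outcome is therefore stable, and $M$ is the unique maximum weight matching. Every stable outcome uses a maximum weight matching, so this is the only balanced outcome.

By induction, a false gate has $p_g=0$ and a true gate has $p_g\ge(k/(k+1))^g>1/2$. So $x_{b_N}=H$ if the circuit is false, and $x_{b_N}>H+1/2$ if it is true. This proves the first claim.

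For the second, take $k=1$ and a true input followed by a chain of $N-1$ OR gates with one input each. The network has $\Theta(N)$ vertices and edges, and $p_g=2^{1-g}$. The denominators of the payoffs have $\Omega(N^2)$ bits in total. □

# C Proof of Corollary 3

For part 1, let $y_v$ be the prescribed value of $v$, or $0$ if it has none. Merge the prescribed vertices into node $0$, and discard the edges between them. Replace each remaining edge $uv$ by an arc $(u,v)$ of cost $y_u-y_v$ and an arc $(v,u)$ of cost $y_v-y_u$. Both have rate equal to the length of the edge.

Potentials with $p_0=0$ correspond to extensions $x_v=y_v+p_v$. The two arcs of an edge have as levels its slope and the negative of its slope. So $p^*$ gives the lex-minimal extension, and Theorem 2 applies.

For part 2, recall that a matrix is *max-balanced* [27] if, for every nonempty proper index set $S$, the blocks $S\times\bar S$ and $\bar S\times S$ have the same largest absolute entry. For each nonzero off-diagonal entry $A_{ij}$, create an arc $(i,j)$ of cost $-\ln|A_{ij}|$ and rate $1$. The matrix $(e^{-p_i}A_{ij}e^{p_j})$ is max-balanced exactly when $p$ is cut-balanced.

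Round the costs up to multiples of $\varepsilon/n$. The optimal potential for the rounded costs is $(\varepsilon/n)$-cut-balanced for the true ones, so by Lemma 5(2) it is within $\varepsilon/2$ of $p^*$. After scaling the rounded costs to integers, Theorem 2 computes it to within $\varepsilon/2$. □
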